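# The critical damping for blow-up in the two-dimensional Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Keller–Segel system with a source $f(u)$ in a disc. Finite-time blow-up occurs, in both the parabolic–elliptic and the fully parabolic system, for damping of size $u^2e^{-\kappa\sqrt{\log u}}$ with $\kappa>2\sqrt2$, and for all weaker damping. This includes $f(u)=au-bu^\alpha$ for every $1<\alpha<2$. In the radial parabolic–elliptic problem the constant $2\sqrt2$ is sharp: if $\kappa<2\sqrt2$, all solutions are global and bounded.

## 1. Introduction

Let $\Omega=B_\ell(0)\subset\mathbb R^2$ and $\tau\ge0$. Let $f$ be locally Lipschitz on $[0,\infty)$ with $f(0)\ge0$. We consider nonnegative solutions of
$$
u_t=\Delta u-\nabla\cdot(u\nabla v)+f(u),\qquad \tau v_t=\Delta v-v+u,\qquad \partial_\nu u=\partial_\nu v=0\ \text{ on }\partial\Omega. \tag{1.1}
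$$
A chemotactic coefficient $\chi>0$ can be removed by passing to $(\chi u,\chi v)$. This does not affect our hypotheses on $f$.

### Known results

Logistic damping $f=au-bu^2$ prevents blow-up in two dimensions for every $b>0$ [12, 16]. Xiang [18] proved the same for $f=au-bu^2/\log^\gamma(u+1)$ with $\gamma<1$, and for $\gamma=1$ under a condition on the parameters and the mass. Le [10] removed that condition for $\gamma=1$ and $\tau=0$. These results hold in general smooth domains. Xiang [18, Remark 1.2] asked whether blow-up can occur for $f=au-bu^\alpha$ with $1<\alpha<2$.

Blow-up despite superlinear damping is known for parabolic–elliptic systems in dimension at least three, by Winkler [17], Fuest [6] and Liu–Wang–Zhou [11]. In two dimensions, Fuest [5] obtained it for a damping coefficient that vanishes at the blow-up point. I know of no blow-up result for (1.1) with $f=au-bu^\alpha$, $b>0$, $\alpha>1$ in two dimensions, nor of one in any dimension when $\tau>0$.

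For $f=0$, planar blow-up is described in detail in [2, 3, 4, 7, 14, 15].

### New results

For $\kappa>0$ and $s\ge 1$ put
$$g_\kappa(s)=s^2e^{-\kappa\sqrt{\log s}}.$$

**Theorem 1 (blow-up).** *Let $\tau\ge0$ and $\kappa>2\sqrt2$. Suppose that $-Cg_\kappa(s)\le f(s)\le Cs$ for large $s$. For every $\mathfrak m>8\pi$ there are smooth radial data with $\int_\Omega u_0=\mathfrak m$ whose solution blows up at a finite time $T$. Moreover, as $t\uparrow T$,*
$$
\sup_{|y|<\ell/\mu(t)}\Big|\mu(t)^2u(\mu(t)y,t)-\frac8{(1+|y|^2)^2}\Big|\to0,\qquad \mu(t)=\sqrt{T-t}\;e^{-(1+o(1))\sqrt{|\log(T-t)|/2}} .
$$

**Theorem 2 (boundedness).** *Let $\tau=0$ and $\kappa<2\sqrt2$. Suppose that $f(s)\le-b_0\,g_\kappa(s)$ for large $s$, with some $b_0>0$. Then every solution with radial $u_0\in C(\overline\Omega)$ is global and uniformly bounded.*

**Corollary.** *Let $a\in\mathbb R$ and $b>0$.*

1. *For every $\tau\ge0$ and $f=au-bu^\alpha$ with $\alpha>1$, blow-up is possible if and only if $\alpha<2$.*
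2. *For $\tau=0$ and $f=au-bu^2e^{-\kappa\sqrt{\log(e+u)}}$, radial blow-up is possible if $\kappa>2\sqrt2$ and impossible if $\kappa<2\sqrt2$.*
3. *For $\tau=0$, the source $au-bu^2/\log^\gamma(e+u)$ prevents radial blow-up for every $\gamma>0$.*

The case $\alpha\ge2$ of part 1 is contained in [18]. We do not decide the endpoint $\kappa=2\sqrt2$, nor whether Theorem 2 extends to nonradial data or to $\tau>0$.

### Ideas

The threshold has a simple heuristic explanation. Let $\sigma=|\log(T-t)|$. In undamped collapse, the ratio $\mu^2/(T-t)$ and the local mass in excess of $8\pi$ are both roughly $e^{-\sqrt{2\sigma}}$. The damping $g_\kappa$ removes mass at the rate $e^{\sqrt{2\sigma}-\kappa\sqrt\sigma}$ per unit of $\sigma$. This loss balances the excess when $\kappa=2\sqrt2$.

We use the partial mass $m$ of Jäger and Luckhaus [8]. For Theorem 1, the defect $Q=rm_r+m^2/2-2m$ in the stationary equation solves a drift–diffusion equation without a potential term. This is a nonlinear analogue of the factorization used for wave maps in [13]. We control $Q$ by barriers and iterate over scales. The lag of $v$ behind $u$ is controlled by compactness and a Liouville theorem, a device familiar from gluing constructions.

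For Theorem 2 we combine three Gaussian moments of $m$. The first of them appears in the blow-up criterion of [1].

## 2. Preliminaries

Problem (1.1) has a unique maximal classical solution, which continues as long as $u$ stays bounded (see [16, 18]). Radial data give radial solutions. Besides heat semigroup estimates and the maximum principle, we use two standard facts [9, Chapters III and IV].

**(P1)** Suppose $u\ge0$ satisfies $u_t\le\nabla\cdot(\nabla u-u\mathbf b)+C(1+u)$ in a cylinder, with $\mathbf b$ bounded in $L^\infty_tL^4_x$ and $u$ bounded in $L^\infty_tL^1_x$. Then $u$ is bounded in smaller cylinders. This holds up to a no-flux boundary, and up to the initial time where the data are bounded.

**(P2)** Consider a system of heat equations coupled through terms of order at most one with bounded coefficients. The interior $W^{2,1}_q$ norms ($q<\infty$) of a solution are bounded by the sup norms of the solution and the forcing. Hence so is its interior $L^\infty_tC^{1,1/2}_x$ norm.

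Given $R>0$ and $t_0$, we often replace $(u,v)$ by
$$\big(R^2u(Rx,t_0+R^2t),\ v(Rx,t_0+R^2t)\big)$$
without changing notation. Then $f$ becomes $f_R(u)=R^4f(R^{-2}u)$, and $\tau v_t=\Delta v-R^2v+u$. For a radial solution define
$$
m=\int_0^ru\,s\,ds,\quad n=-rv_r,\quad h=m-n,\quad F=\int_0^rf_R(u)\,s\,ds,\quad Q=rm_r+\frac{m^2}2-2m .
$$
Since $Q_r/r=ru_r+mu$, we have
$$
m_t=m_{rr}+\frac{n-1}rm_r+F=\frac{Q_r}r-hu+F. \tag{2.1}
$$
Applying $r\partial_r+m-2$ gives
$$
\mathcal LQ=-\frac hrQ_r-u(rh_r-2h)+rF_r+(m-2)F,\qquad \mathcal L:=\partial_t-\partial_r^2-\frac{m-3}r\partial_r . \tag{2.2}
$$
The equation for $v$ gives
$$
\tau h_t-h_{rr}+\frac{h_r}r=\tau m_t+R^2n\quad(\tau>0),\qquad h=R^2\int_0^rv\,s\,ds\quad(\tau=0). \tag{2.3}
$$

## 3. Proof of Theorem 1

Put
$$
M_\mu=\frac{4r^2}{\mu^2+r^2},\qquad U_\mu=\frac{8\mu^2}{(\mu^2+r^2)^2},\qquad \Lambda(y)=\log(1+y^2)-\frac{y^2}{1+y^2}.
$$
The partial mass of $U_\mu$ is $M_\mu$, and its defect $Q$ vanishes. Also $\Lambda'=2y^3/(1+y^2)^2$, so $\Lambda''+(M_1-3)\Lambda'/y=0$. We write $\varphi$ for the polar angle and $\langle r\rangle=\sqrt{1+r^2}$.

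### 3.1. A Liouville theorem

**Lemma 3.** *Let $\tau>0$. Suppose that $qr^{-2}e^{2i\varphi}$ and $kr^{-1}e^{i\varphi}$ are smooth on $\mathbb R^2\times(-\infty,0]$, where $q(r,t)$ and $k(r,t)$ satisfy*
$$
q_t=(r\partial_r+M_1-2)z,\qquad k_t=\tau^{-1}(k_{rr}-k_r/r)+z,\qquad z=q_r/r-U_1k .
$$
*If $|q|\le C\min(1,r^3)$ and $|k|\le Cr$, then $q=k=0$.*

*Proof.* Let $P=r^2U_1$, so that the first equation reads $q_t=rP(z/P)_r$. For $X=(q,k)$ put
$$|X|^2=q^2/P+k^2,\qquad \mathbb DX=\big(z/\sqrt{U_1},\ k_r/\sqrt\tau\big).$$
Then $|\mathbb D(\zeta X)-\zeta\,\mathbb DX|\le C|\zeta_r||X|$ for scalar functions $\zeta$.

Smoothness means that $q/r^4$ and $k/r^2$ are smooth at $r=0$. For pairs $Y$ with this property and bounded support, integration by parts gives
$$
\int_0^\infty\big(\langle X_t,Y\rangle+\mathbb DX\cdot\mathbb DY\big)\frac{dr}r=0 .
$$
Let $\iint_\rho$ denote integration over $(0,\rho)\times(-\rho^2,0)$ against $dr\,dt/r$. Testing with $\zeta^2X$ and $\zeta^2X_t$, for a parabolic cutoff $\zeta$, yields
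$$
\iint_\rho|\mathbb DX|^2\le \frac C{\rho^{2}}\iint_{2\rho}|X|^2,\qquad \iint_\rho|X_t|^2\le \frac C{\rho^{2}}\iint_{2\rho}|\mathbb DX|^2 .
$$
These inequalities also apply to the solution $X_t$. Since $\iint_\rho|X|^2\le C\rho^4$, we get $\iint_\rho|X_{tt}|^2\le C\rho^{-4}$. Thus $X_{tt}=0$, and boundedness in time gives $X_t=0$.

The first inequality now gives $\int_0^\infty|\mathbb DX|^2dr/r<\infty$. Stationarity gives $z=cP$, and $c=0$ because $P^2/U_1\to8$ at infinity. Then $k$ is a multiple of $r^2$, so $k=0$. Finally $q_r=0$, so $q=0$. ∎

### 3.2. Initial data

Fix $\kappa_1\in(\sqrt2,\kappa/2)$. We use two small parameters. The number $R^2$ approximates the time left until blow-up, and $R\lambda$ is the concentration scale. Write
$$\sigma=\log R^{-2},\qquad L=\log\lambda^{-2},\qquad D=\ell/(2R).$$
Call $(R,\lambda)$ *admissible* if $L\le\kappa_1\sqrt\sigma$. For admissible pairs, as $\lambda\to0$,
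$$
R=o(\lambda^j)\ \text{ for every }j,\qquad e^{-\kappa\sqrt\sigma}=o(\lambda^4). \tag{3.1}
$$

For the initial data take $L=\sqrt{2\sigma}$ large. In the variables rescaled by $R$, solve
$$
rm_r+m^2/2-2m=2\lambda^2\Lambda(r/\lambda),\qquad m(\lambda)=2 .
$$
With $s=r^2/\lambda^2$ and $m=sy(s)$, this becomes
$$y'=-y^2/4+\lambda^2s^{-2}\Lambda(\sqrt s),\qquad y(1)=2.$$
The forcing is smooth and positive on $[0,\infty)$. For small $\lambda$, the solution is therefore smooth and positive on $[0,\infty)$, and close to $4/(1+s)$ on $[0,1]$. Hence $u_0=m_r/r$ is a smooth radial function with $u_0(0)>0$. It is positive everywhere because $ru_{0,r}+mu_0=Q_r/r>0$.

On the whole disc $Q=o(1)$, and $m\ge M_\lambda$ for $r\ge\lambda$. In the original variables it follows that $m=4+o(1)$ and $u_0=o(1)$ for $r\ge\ell/8$.

Modify $u_0$ on $r>3\ell/4$ so that its mass is $\mathfrak m$. Keep it smooth, positive and uniformly bounded there, and constant near $\partial\Omega$. If $\tau>0$, let
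$$v_0(r)=\int_r^\ell\zeta(s)m(s)\,\frac{ds}s,$$
where the cutoff $\zeta$ equals $1$ on $[0,3\ell/4]$ and $0$ near $\ell$. Then $h(r,0)=0$ for $r\le3\ell/4$.

We extend the solution to negative times by its initial value.

**Lemma 4.** *Uniformly for these data and for $t<\min(1,T_{\max})$, the mass is bounded, and $u+|v_r|\le C$ on $\ell/4\le r\le\ell$.*

*Proof.* The mass bound follows from $f(s)\le C(1+s)$. If $\tau=0$, then $|v_r|\le C/r$ and (P1) applies.

Let $\tau>0$. The data $v_0$ are bounded in $W^{1,3/2}(\Omega)$, and by semigroup estimates so is $v$. Thus $\tau v_t-v_{rr}$ is bounded in $L^\infty_tL^1(\ell/8,\ell)$. After a cutoff, the one-dimensional estimate $\|\partial_re^{t\partial_r^2}\|_{L^1\to L^4}\le Ct^{-7/8}$ bounds $v_r$ in $L^\infty_tL^4(\ell/7,\ell)$. Then (P1) bounds $u$ for $r\ge\ell/6$. The corresponding $L^4\to L^\infty$ estimate bounds $v_r$ for $r\ge\ell/4$. ∎

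### 3.3. Passing from one scale to the next

We shall choose, in this order, a small absolute constant $\theta$, a small constant $\eta$, and a large constant $K$. Put
$$N=e^{12}K,\qquad t_1=1-\theta^2,\qquad \Theta=\log\theta^{-2}.$$

Given $(t_0,R,\lambda)$, work in the rescaled variables. Define $\mu(t)$ and $W(r,t)$ by
$$
m(\mu(t),t)=2,\qquad Q=2\lambda^2\big(\Lambda(r/\lambda)+W\big).
$$
Introduce the weights
$$
B(r)=\frac4\pi\int_0^{2r/(\theta\lambda)}\frac{s^2\,ds}{(1+s^2)^2},\qquad \omega=B\langle r\rangle .
$$
The function $B$ increases from $0$ to $1$, and $rB'\le3B$. Consider the bounds, on the whole disc,
$$
|W|\le N\omega,\qquad |h|\le\eta N\lambda r,\qquad \theta\lambda/2\le\mu\le2\lambda . \tag{H}
$$
We call the solution *prepared at* $(t_0,R,\lambda)$ if (H) holds for $-1\le t\le0$ and, at $t=0$,
$$
|W|\le K\omega,\qquad |h|\le\tfrac12\eta N\lambda r,\qquad \mu=\lambda .
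$$
Extending $W$ by zero outside the disc, set
$$[W]=\int_{\mathbb R^2}|W(|x|,0)|e^{-|x|^2/8}dx.$$

Below, $A$ denotes absolute constants. Constants $C$ may depend on $\theta,\tau,f,\ell,\mathfrak m$, but not on $\eta$, $K$, $R$ or $\lambda$. The symbol $o(1)$ refers to $\lambda\to0$ with $\theta,\eta,K$ fixed, uniformly over the solutions and admissible pairs considered.

**Proposition 5.** *The constants $\theta,\eta,K$ can be chosen so that the following holds. Suppose a solution from §3.2 is prepared at $(t_0,R,\lambda)$, where $0\le t_0\le1/2$, the pair $(R,\lambda)$ is admissible, and $\lambda$ is sufficiently small. Then the solution exists and satisfies* (H) *for $0\le t\le t_1$. It is prepared at $(t_0+R^2t_1,\tilde R,\tilde\lambda)$, where*
$$
\frac{\tilde R}R=\theta+o(1),\qquad \frac{\lambda^2}{\tilde\lambda^2}=1+\frac{\Theta-c}L,\qquad |c|\le A[W],\qquad [\tilde W]\le\tfrac12[W]+o(1). \tag{3.2}
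$$

*Proof.* Suppose (H) holds on $[-1,t_*]$, where $0\le t_*\le t_1$. Steps 1–5 improve (H) strictly on $[0,t_*]$. Write
$$
d=\lambda+r,\qquad d_1=\min(d,1),\qquad \Xi=\lambda r/d^4 .
$$
Then $\omega\asymp(r/d)^3(1+r)$, $B'/r\asymp\Xi$ and $d_1(1+r)\asymp d$. We may assume $N\le L$. By Lemma 4 and (3.1),
$$
|W|=o(1)\omega,\qquad |h|=o(1)\lambda r\qquad\text{for }r\ge D . \tag{3.3}
$$

**Step 1. The profile and the source.** We claim that
$$
|m-M_\mu|+r^2|u-U_\mu|\le C\lambda^2L(1+r)\,r^2/d^2 . \tag{3.4}
$$
By (H), $|Q|\le C\lambda^2L(r/d)^3(1+r)$. The difference $z=m-M_\mu$ satisfies
$$rz_r+\alpha z=Q,\qquad z(\mu)=0,\qquad \alpha=\tfrac12(m+M_\mu)-2.$$
Therefore
$$
z(r)=\int_\mu^r\exp\Big(-\int_s^r\alpha\,\frac{ds'}{s'}\Big)Q(s)\,\frac{ds}s .
$$
For $\mu\le s\le r$ we have $m\ge2$, so the exponential is at most $Cs/r$. For $r\le s\le\mu$ we have $m\le2$, so it is at most $Cr/s$. The latter bound gives $m\le Cr/\lambda$ on $[0,\mu]$, which improves it to $C(r/s)^2$. This proves the estimate for $z$. The estimate for $u$ follows from $r^2(u-U_\mu)=Q-\alpha z$, since $m$ is bounded.

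In particular,
$$
m\le Cr^2/d^2,\qquad u\le C\lambda^2d^{-4}+C\lambda^2L(1+r)d^{-2}\le Cd_1^{-2}. \tag{3.5}
$$
So the unscaled density is at most $C(R\lambda)^{-2}$. Since $g_\kappa(s)/s$ is eventually increasing, (3.1) gives
$$|f_R(u)|\le CR^4+C\lambda^{-2}e^{-\kappa\sqrt\sigma}u=CR^4+o(\lambda^2)u.$$
Hence
$$
|F|\le o(\lambda^2)\,r^2/d^2,\qquad r|F_r|\le o(\lambda^2)(1+r)\,r^2/d^2 . \tag{3.6}
$$

If $\tau=0$, then $\|v\|_\infty\le C\|u\|_{4/3}\le C(R\lambda)^{-1/2}$ in the original variables. By (2.3),
$$
|h|/r+|rh_r-2h|/r^2=o(\lambda)\qquad(\tau=0). \tag{3.7}
$$

**Step 2. Derivative bounds.** We claim that for $r\le D$ and $0\le t\le t_*$,
$$
|rh_r-2h|\le C\eta^{1/3}N\lambda\frac{r^2}{d_1},\qquad |Q_r|\le C\lambda^2\Big(N+\log\frac{d_1}\lambda\Big)\frac{(1+r)r^2}{d^2d_1}. \tag{3.8}
$$
To remove the coordinate singularity, set
$$\mathbf Q=Qr^{-2}e^{2i\varphi},\quad \mathbf h=hr^{-1}e^{i\varphi},\quad \mathbf m=mr^{-1}e^{i\varphi},\quad \partial_\pm=\partial_1\pm i\partial_2.$$
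The fields $\mathbf Q=\partial_+\mathbf m+\mathbf m^2/2$ and $\mathbf h=\mathbf m+\partial_+v$ are regular across the origin. Moreover, $|\partial_-\mathbf Q|=|Q_r|/r^2$ and $|\partial_+\mathbf h|=|rh_r-2h|/r^2$. Equations (2.2) and (2.3) become
$$
\begin{aligned}
\mathbf Q_t&=\Delta\mathbf Q+(\mathbf m-\mathbf h)\partial_-\mathbf Q-u\,\partial_+\mathbf h+E_1,&|E_1|&\le C\lambda^2(1+r)d^{-2}d_1^{-2},\\
\mathbf h_t&=\tau^{-1}\Delta\mathbf h+\partial_-\mathbf Q-u\mathbf h+E_2,&|E_2|&\le C\lambda^2d_1^{-3}.
\end{aligned}\tag{3.9}
$$
The second equation is used only when $\tau>0$. The bounds on $E_1,E_2$ follow from (3.1) and (3.6).

System (3.9) also holds for the constant extension to negative original times, on $|x|\le3D/2$. There the explicit data give $|\Delta\mathbf Q|\le C\lambda^2d^{-4}$ and $|\partial_-\mathbf Q|\le C\lambda^2d^{-3}$, while $\mathbf h=0$ or (3.7) holds. We use this extension only at the first scale, where $t_0=0$.

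Let $\tau>0$. Take the backward parabolic cylinder of radius $\varrho=d_1/2$ at a point with $|x|\le D+1$ and $t\ge-1/2$, and rescale it to unit size. By (3.5), the pair $(\varrho\mathbf Q,\mathbf h)$ solves a system with bounded coefficients. Both the pair and the forcing are bounded by $CN\lambda$. By (P2), its $C^{1,1/2}$ norm is at most $CN\lambda$. Interpolating with $|\mathbf h|\le\eta N\lambda$ gives $d_1|\nabla\mathbf h|\le C\eta^{1/3}N\lambda$. This is the first bound in (3.8). For $\tau=0$ that bound follows from (3.7).

Now apply (P2) to the first equation alone. Each of $|\mathbf Q|$, $d_1^2u|\partial_+\mathbf h|$ and $d_1^2|E_1|$ is at most
$$C\lambda^2\big(N+\log(d_1/\lambda)\big)(1+r)d^{-2}.$$
This gives the second bound in (3.8).

**Step 3. Improving the bound on $h$.** We show that for each $\eta$, if $K$ is large and then $\lambda$ is small,
$$
|h|\le\tfrac34\eta N\lambda r\qquad(0\le t\le t_*). \tag{3.10}
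$$
By (3.7) we may assume $\tau>0$. From (2.1), (2.3), (3.6) and (3.8),
$$
\Big|\tau h_t-h_{rr}+\frac{h_r}r+(R^2+\tau u)h\Big|=\Big|\tau\frac{Q_r}r+\tau F+R^2m\Big|\le CN\lambda^{3/2}r^{-3/2}+o(\lambda)r .
$$
The operator $-\partial_r^2+r^{-1}\partial_r$ maps $r^{1/2}$ to $\frac34r^{-3/2}$, and $r$ to $1/r$. Comparison on $[0,D]$, using (3.3), gives
$$
|h|\le(\tfrac12\eta N+t)\lambda r+CN\lambda^{3/2}r^{1/2}.
$$
If $\eta N\ge8$, this proves (3.10) for $r\ge C\eta^{-2}\lambda$.

Suppose the assertion fails in the remaining region. Then there are $N_j\to\infty$, numbers $\lambda_j$ as small as we wish, and times $s_j\ge0$ at which it fails. Put $\mu_j=\mu(s_j)$ and
$$
(q_j,k_j)(r,t)=\frac{(Q,h)(\mu_jr,\ s_j+\mu_j^2t)}{N_j\lambda_j^2},\qquad t\le0 .
$$
By (2.1) and Step 2, $|m_t|\le CN_j$ for $r\le2\lambda_j$ at the times concerned. With (3.4), this shows that $\mu(s_j+\mu_j^2t)/\mu_j\to1$ locally uniformly in $t$. Hence the rescaled coefficients $m,u,h$ in (3.9) converge to $M_1,U_1,0$. The rescaled forcing is locally $O(1/N_j)$.

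By (P2), a subsequence of the complex fields associated with $(q_j,k_j)$ converges locally uniformly on $\mathbb R^2\times(-\infty,0]$. The limit is a smooth solution of the system in Lemma 3. It satisfies $|k|\le Cr$. It also satisfies $|q|\le C\min(1,r^3)$, because the term $\Lambda/N_j$ disappears in the limit. So the limit is zero. Thus $k_j(r,0)/r\to0$ uniformly for bounded $r$, a contradiction.

**Step 4. Improving the bound on $W$.** We use the elementary estimates
$$
\frac{(1+r)r^2}{d^2}\le C(\Xi+\omega),\qquad \lambda L^2\frac{(1+r)r^2}{d^2d_1}=o(1)(\Xi+\omega).
$$
For the second, treat $d\le L^{-2}$ and $d\ge L^{-2}$ separately. Inserting (H), (3.5), (3.6) and (3.8) in (2.2), we obtain
$$
\lambda^{-2}|\mathcal LQ|\le C\eta^{1/3}N\,\Xi+o(1)(\Xi+\omega).
$$
For any constant $\nu\in[\theta\lambda/2,2\lambda]$, (3.4) gives
$$
|\mathcal L\Lambda(r/\nu)|=|M_\nu-m|\,\frac{2r^2}{(\nu^2+r^2)^2}\le C\Xi+o(1)\omega .
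$$
Consequently
$$
|\mathcal LW|\le\epsilon K\,\Xi+o(1)\omega,\qquad \epsilon=C(\eta^{1/3}+K^{-1}). \tag{3.11}
$$
We can make $\epsilon$ as small as we need by choosing $\eta$ and then $K$.

A direct computation gives
$$\mathcal LB=(1+M_{\theta\lambda/2}-m)B'/r.$$
Since $M_\mu\le M_{\theta\lambda/2}$, (3.4) implies
$$
\mathcal LB\ge C^{-1}\Xi-o(1)\mathbf 1_{\{r\ge1\}}. \tag{3.12}
$$
Also $\mathcal L\langle r\rangle=-\langle r\rangle^{-3}-(m-3)/\langle r\rangle\ge-3$, and $2B'\langle r\rangle'\le6B$. Therefore
$$\mathcal L\omega\ge C^{-1}\Xi-10\omega.$$
For small $\epsilon$ it follows that $\mathcal L(Ke^{11t}\omega)\ge|\mathcal LW|$. Comparison on $[0,D]$ and (3.3) give
$$
|W|\le e^{11}K\omega\qquad(0\le t\le t_*). \tag{3.13}
$$

**Step 5. The motion of the scale.** By (2.1),
$$
\frac d{dt}\int_0^{1/L}(4-m)\,r\,dr=-Q(1/L,t)+\int_0^{1/L}(hu-F)\,r\,dr=-2\lambda^2L(1+o(1)),
$$
because the last integral is $O(N\lambda^2)$. By (3.4),
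$$
\int_0^{1/L}(4-m)\,r\,dr=2\mu^2\log\big(1+(L\mu)^{-2}\big)+O(\lambda^2/L)=2\mu^2L+o(\lambda^2L).
$$
Therefore
$$
\mu(t)^2=\lambda^2(1-t+o(1)). \tag{3.14}
$$

Estimates (3.10), (3.13) and (3.14) improve (H) strictly. The functions $W/\omega$ and $h/r$ are continuous up to $r=0$, and (H) bounds $u$. By continuation, the solution exists and all these estimates hold up to $t_1$.

**Step 6. Behaviour away from the core.** Let $\overline W=e^{t\Delta}W(\cdot,0)$ on $\mathbb R^2$, and put $c=\overline W(0,t_1)$. Then $|c|\le3K$ and $|c|\le A[W]$.

On compact subsets of $\{r>0\}$ we have
$$W_t-\Delta W=\mathcal LW+(m-4)W_r/r=o(1).$$
Also $|W-\overline W|\le AK\langle r\rangle$, and this difference vanishes at $t=0$. For fixed $\varepsilon>0$, compare it with $\varepsilon(\log(1/r)+r^2+5t)$ on a sufficiently wide fixed annulus. This shows that
$$
W-\overline W=o(1)\quad\text{locally uniformly on }\{r>0\}\times[0,t_1]. \tag{3.15}
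$$
The heat kernel formula gives
$$
|\overline W(x,t)-c|\le AK(|x|+\theta)\quad(t_1-\theta\le t\le t_1),\qquad |\overline W(x,t_1)-c|\le A|x|e^{|x|^2}[W]. \tag{3.16}
$$
For the second bound, note that the gradient of the kernel is at most $Ae^{-|x-y|^2/5}\le Ae^{|x|^2-|y|^2/8}$.

**Step 7. The new parameters.** Define $\tilde\lambda$ by (3.2). Put
$$\mu_1=\mu(t_1),\qquad \tilde\theta=\mu_1/\tilde\lambda=\theta+o(1),\qquad \tilde R=\tilde\theta R.$$
We continue to use the old variables. The new interval $[-1,0]$ corresponds to $[t_1-\tilde\theta^2,t_1]$.

The required conditions on $\mu$ follow from (3.14). Those on $h$ hold because rescaling gains the factor $\tilde\theta\lambda/\tilde\lambda<1/2$. The new weight satisfies $\tilde\omega\ge\omega$. For each fixed $\rho>0$ and small $\lambda$, it also satisfies $\tilde\omega\ge\frac12(1+r/\theta)$ on $r\ge\rho$.

The new remainder is
$$
\tilde W=\frac{Q}{2\tilde\lambda^2}-\Lambda(r/\mu_1)=W+\Lambda(r/\lambda)-\Lambda(r/\mu_1)+\frac{\Theta-c}L\big(\Lambda(r/\lambda)+W\big).
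$$
By Step 4, it satisfies (3.11). For small $\lambda$ we have $\Lambda(r/\lambda)\le2L\omega$ and $|\Lambda(r/\lambda)-\Lambda(r/\mu_1)|\le C\omega$. Thus, for large $K$,
$$|\tilde W|\le(e^{11}K+7K+C)\omega\le N\omega\le N\tilde\omega\quad\text{on }[0,t_1].$$
It remains to prove $|\tilde W|\le K\tilde\omega$ at $t_1$ and to estimate $[\tilde W]$.

For each fixed $\rho>0$, the formula for $\tilde W$ and (3.14) give
$$
\tilde W=W-c+o(1)\langle r\rangle\qquad(r\ge\rho). \tag{3.17}
$$
Use (3.15) and (3.16) for $r\le1$, and (3.13) for $r\ge1$. If the absolute constant $\theta$ is small enough, then
$$
|\tilde W|\le AK(r+\theta)\le\tfrac K8(1+r/\theta)\qquad(r\ge\rho,\ \ t_1-\theta\le t\le t_1). \tag{3.18}
$$
This gives the required bound for $r\ge\rho$.

Fix $\rho\le\theta$ with $2e^{12}e^{-\theta/\rho^2}\le1/6$. On $[0,\rho]$ put $Z=B(2-r^2/\rho^2)$. By (3.12),
$$
\mathcal LZ\ge\mathcal LB+2(m-2)B/\rho^2\ge C^{-1}\Xi+\rho^{-2}Z .
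$$
The last inequality is immediate where $m\ge3$. Where $m<3$ we have $r\le C\lambda$, so $\mathcal LB\ge B/(C\lambda^2)$ absorbs the other terms.

By (3.11) and (3.18), comparison on $[0,\rho]\times[t_1-\theta,t_1]$ gives
$$
|\tilde W|\le\Big(\frac K3+2Ne^{-(t-t_1+\theta)/\rho^2}\Big)Z .
$$
At $t=t_1$ the right side is at most $KB\le K\tilde\omega$. So the solution is prepared at the new scale.

Finally, (3.15)–(3.17) and the bound $|\tilde W|\le K\tilde\omega$ give
$$
[\tilde W]\le A\theta[W]\int_{\mathbb R^2}|x|e^{\theta^2|x|^2-|x|^2/8}dx+o(1)\le\tfrac12[W]+o(1)
$$
for small $\theta$. ∎

### 3.4. Iteration

Take the data of §3.2, with parameters $(R_0,\lambda_0)$ and $L_0^2=2\sigma_0$. They have $W=0$ for $r\le3D/2$. By their construction, (3.3) and (3.7), they are prepared at $(0,R_0,\lambda_0)$, and $[W_0]=o(1)$.

Apply Proposition 5 repeatedly. By (3.2),
$$
\sigma_{k+1}-\sigma_k=\Theta+o(1),\qquad L_{k+1}^2-L_k^2=2\Theta+O([W_k])+o(1),\qquad [W_{k+1}]\le\tfrac12[W_k]+o(1).
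$$
If $\lambda_0$ is small enough, induction shows that $[W_k]$ stays as small as we wish and that $\lambda_k$ decreases. It also shows that $L_k^2\le\kappa_1^2\sigma_k$, because $\kappa_1^2>2$. The total elapsed time is at most $2R_0^2<1/2$. Hence the iteration never stops.

It follows that $\lambda_k\to0$, then that $[W_k]\to0$, and then that $L_k^2/\sigma_k\to2$.

Let $T=t_1\sum_kR_k^2$. During the $k$th step, $T-t\asymp R_k^2$, and the concentration scale in the original variables is comparable to
$$R_k\lambda_k=R_k\,e^{-(1+o(1))\sqrt{\sigma_k/2}}.$$
Convergence to the profile follows from (3.4). In particular, $\|u(t)\|_\infty\to\infty$ as $t\uparrow T$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We keep only the notation of §2, with $R=1$. Constants may depend on the solution.

Write $f=C_0-g$, where $C_0=\sup f$ and $g\ge0$. Since $f(s)\le C-s$, the mass is bounded. So is the integral of $\int_\Omega g(u)$ over any time interval of length at most one. By (2.3) and the $L^2$ bound on $v$, we have $0\le h\le Cr$ and $|n|\le C$. By (P1), $u(\ell,t)$ is bounded.

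Suppose the theorem fails. Then there are $T_j\uparrow T_{\max}\le\infty$ with $\|u(T_j)\|_\infty\to\infty$. For $T=T_j$ use the variables
$$
S=T-t=e^{-\sigma},\qquad \xi=\frac{r^2}{4S},\qquad \sigma\ge\sigma_0,
$$
where $\sigma_0$ is large and fixed. Extend $m$ as a constant beyond the boundary, and put $w=m-4$. All constants below are independent of $j$.

### Step 1. Moment identities

Let $\psi(\xi)$ be such that $\psi$, $(1+\xi)\psi'$ and $\xi\psi''$ are bounded and continuous. Testing the equation for $u$ gives
$$
\frac d{d\sigma}\int\psi\,dm=\int\Big[\xi\psi''+\Big(1+\xi-\frac m2\Big)\psi'\Big]dm-S\int_0^\ell\psi\,g(u)\,r\,dr+O(e^{-\sigma/2}). \tag{4.1}
$$
The error consists of the boundary term and the term with $C_0$, both $O(S)$, and of $\frac12\int h\psi'\,dm=O(\sqrt S)$.

If $\psi(\xi)=\int_\xi^\infty\phi$, then $\int\psi\,dm=\int\phi\,m\,d\xi$. In that case the first term on the right of (4.1) equals
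$$
-\int\big[\xi\phi'+(\xi-1)\phi\big]\,dm-4\phi(0)-\frac14\int\phi'w^2\,d\xi .
$$

Define, with integrals over $(0,\infty)$,
$$
a=\int we^{-\xi}d\xi,\qquad b=\int w\,\xi e^{-\xi}d\xi,\qquad c=\int w\,\xi e^{-\xi}\log\xi\,d\xi,
$$
and
$$
Y=b-a=\int\xi e^{-\xi}dm\ge0,\qquad V=\int w^2e^{-\xi}d\xi,\qquad G=S\int_0^\ell e^{-\xi}g(u)\,r\,dr .
$$
The functions $\psi$ belonging to $a,b,c$ are $e^{-\xi}$, $(1+\xi)e^{-\xi}$ and $\int_\xi^\infty se^{-s}\log s\,ds$. All three are positive. Hence
$$
\begin{aligned}
a'&=a+V/4-G+O(e^{-\sigma/2}),\\
b'&\le-\tfrac14\int w^2(1-\xi)e^{-\xi}d\xi-G+Ce^{-\sigma/2},\\
c'&\le-Y-\tfrac14\int w^2\big(1+(1-\xi)\log\xi\big)e^{-\xi}d\xi+Ce^{-\sigma/2}.
\end{aligned}\tag{4.2}
$$

Fix $k\ge2$ with $\sqrt{2(k+2)}\ge2+\frac12\sup m$, and put
$$
Z=\int\frac{\xi^k}{(1+\xi)^{k+1}}\,dm,\qquad \mathcal E=|b|+Y+Z .
$$
For the weight $\psi$ defining $Z$, the bracket in (4.1) is $-\psi(1+O(1/\xi))$ at infinity and $O(\xi)$ at zero. Thus
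$$
Z'\le-Z/2+CY+Ce^{-\sigma/2}. \tag{4.3}
$$

Next take $\psi'=\xi^k(1+\xi)^{-k-2}$ with $\psi(0)=0$. The bracket in (4.1) is then
$$
\Big(\frac{k+2}{1+\xi}+1+\xi-2-\frac m2\Big)\psi'\ge\tfrac12(1+\xi)\psi' .
$$
Integrating in $\sigma$ bounds $\int Z\,d\sigma$. Since $a$ is bounded, (4.2) also gives
$$a(\sigma)\le\int_\sigma^\infty e^{\sigma-s}(G+Ce^{-s/2})\,ds,$$
and we know that $\int G\,d\sigma\le C$. Together these yield
$$
\int_{\sigma_0}^\infty(Z+a_+)\,d\sigma\le C. \tag{4.4}
$$

### Step 2. Two differential inequalities

First we show that
$$
V+G\ge C^{-1}\nu,\qquad \nu=e^{-\kappa\sqrt\sigma/2}. \tag{4.5}
$$
Suppose $V\le\nu$. Then $m\ge3$ at $\xi=2\nu$, since otherwise $V\ge1-e^{-2\nu}>\nu$. Put $\rho^2=8S\nu$. The set $\{r\le\rho,\ u\ge\rho^{-2}\}$ has $dm$-measure at least $5/2$. Since $g_\kappa(s)/s$ is eventually increasing,
$$
G\ge C^{-1}S\rho^{-2}e^{-\kappa\sqrt{\log\rho^{-2}}}\ge C^{-1}\nu^{-1}e^{-\kappa\sqrt\sigma}=C^{-1}\nu .
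$$
This proves (4.5).

For $\xi\ge1/2$ we have $|w(\xi)-w(1)|\le C\xi Z$. Integration by parts gives $|b-w(1)|\le CY$ and $|c|\le C(|w(1)|+Y+Z)$. Therefore
$$
|w(\xi)|\le C\xi\,\mathcal E\quad(\xi\ge\tfrac12),\qquad |a|+|c|\le C\mathcal E. \tag{4.6}
$$
In particular, $b'\le-V/8-G+C(\mathcal E^2+e^{-\sigma/2})$.

Put $P=a+4b=5b-Y$. Since $a\le P/5$, (4.2) and (4.5) give
$$
P'\le P/5-C^{-1}e^{-\kappa\sqrt\sigma/2}+C(\mathcal E^2+e^{-\sigma/2}). \tag{4.7}
$$

For a constant $0<\delta\le1$ put $J_\delta=b+\delta(c-a)$. By (4.2),
$$
J_\delta'\le-\delta b-\frac14\int w^2\big[(1-\xi)(1+\delta\log\xi)+2\delta\big]e^{-\xi}d\xi+Ce^{-\sigma/2}.
$$
The bracket is nonnegative on $[e^{-1/\delta},1]$. Below this interval use $|w|\le C$, and above it use (4.6). This gives
$$
J_\delta'\le-\delta b+Ce^{-1/\delta}+C(\mathcal E^2+e^{-\sigma/2}), \tag{4.8}
$$
with $C$ independent of $\delta$.

### Step 3. The limit $j\to\infty$

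By (4.1), the moments $\int\psi\,dm$ have uniformly bounded variation on bounded $\sigma$-intervals. Helly's theorem and a diagonal argument give a subsequence along which the monotone functions $m(\cdot,\sigma)$ converge almost everywhere, for every $\sigma$. The quantities $a,b,c,Y,V,Z$ then converge pointwise and boundedly.

We use the same letters for the limits. The bounds (4.4) and (4.6) persist. So do (4.3), (4.7), (4.8) and
$$a'\le a+V/4+Ce^{-\sigma/2},$$
each in integrated form between any two times.

Since $Z'\le C$ and $a'\le C$, (4.4) implies $Z\to0$ and $a_+\to0$ as $\sigma\to\infty$. The oscillation of $w$ on compact subsets of $(0,\infty)$ therefore tends to zero. Hence $w-a\to0$ locally uniformly, $Y\to0$, and $V-a^2\to0$. We obtain
$$
a'\le a+a^2/4+o(1),\qquad -4\le a\le o(1).
$$
Because $a+a^2/4<0$ on $(-4,0)$, either $a\to-4$ or $a\to0$. We exclude both cases.

### Step 4. The case $a\to-4$

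Here the limit satisfies $m\to0$ locally uniformly in $\xi$. Choose $X$ large. Then fix $S=e^{-\sigma}$ so small that $\rho=\sqrt{XS}<\min(1,\ell/2)$ and, in the original variables,
$$m(2\rho,T_j-S)\le1/2\quad\text{for all large }j.$$

Let $\zeta$ be a radial cutoff equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Since $|n|\le C$ and $f\le C_0$, we have $\frac d{dt}\int\zeta\,dm\le C\rho^{-2}$. Therefore
$$
m(\rho,t)\le\tfrac12+C/X\le1\qquad(T_j-S\le t\le T_j).
$$
For $r\le\rho$ we then have $n\le m\le1$, so (2.1) gives $m_t\le m_{rr}+C$. Since $m(0,t)=0$, comparison with the one-dimensional heat equation gives $m\le C'r$ on $[T_j-S/2,T_j]$, with $C'$ independent of $j$.

Thus $|\nabla v|=|m-h|/r$ is uniformly bounded on these intervals. By (P1), $\|u(T_j)\|_\infty$ is bounded, a contradiction.

### Step 5. The case $a\to0$

Now $\mathcal E\to0$. Introduce the envelopes
$$
E(\sigma)=\sup_{s\ge\sigma_0}e^{-|s-\sigma|/20}\big(\mathcal E(s)+e^{-s/20}\big),\qquad \beta(\sigma)=\sup_{s\ge\sigma_0}e^{-|s-\sigma|/20}\big(b_+(s)+e^{-s/20}\big).
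$$
Both tend to zero, and their logarithms are $\frac1{20}$-Lipschitz.

*A lower bound for $\beta$.* Since $P$ is bounded, we may integrate (4.7) against $e^{-s/5}$ over $(\sigma,\infty)$. This gives
$$
Y+C^{-1}e^{-\kappa\sqrt\sigma/2}\le5b+CE^2 . \tag{4.9}
$$
Hence $Y+|b|\le C(\beta+E^2)$. By (4.3), the same bound holds for $Z$. Since $E\to0$ and $\beta\ge e^{-\sigma/20}$, it follows that
$$\mathcal E+e^{-\sigma/20}\le C\beta+E/2\quad\text{for all }\sigma\ge\sigma_0.$$
Taking envelopes gives $E\le C\beta$. Then (4.9) yields
$$
\beta(\sigma)\ge C^{-1}e^{-\kappa\sqrt\sigma/2}. \tag{4.10}
$$

*An upper bound for $\beta$.* Suppose that $\beta\le e^{-L}$ on $[\sigma,\infty)$, with $L$ large. Take $\delta=1/(L+2\log L)$. On this half-line, (4.6) and (4.8) give
$$
|J_\delta-b|\le Ce^{-L}/L,\qquad J_\delta'\le-\delta J_\delta+Ce^{-L}/L^2 .
$$
Therefore $b(s)\le e^{-L}(e^{-\delta(s-\sigma)}+C/L)$ for $s\ge\sigma$. Splitting the supremum that defines $\beta$ at $\sigma$, we get
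$$
\beta(s)\le e^{-L}\big(e^{-\delta(s-\sigma)}+C/L+e^{-(s-\sigma)/20}\big)\qquad(s\ge\sigma).
$$
Consequently, for each $\varepsilon\in(0,1)$ and all sufficiently large $L$,
$$
\beta\le e^{-L}\ \text{ on }[\sigma,\infty)\quad\Longrightarrow\quad \beta\le e^{-(L+1-\varepsilon)}\ \text{ on }[\sigma+L,\infty).
$$
Since $\beta\to0$, this iteration can be started. After $i$ steps, $L_i\sim(1-\varepsilon)i$ and $\sigma_i\sim(1-\varepsilon)i^2/2$. As $\varepsilon$ is arbitrary,
$$
\beta(\sigma)\le e^{-(\sqrt2-o(1))\sqrt\sigma}.
$$
This contradicts (4.10), because $\kappa/2<\sqrt2$. Theorem 2 follows. ∎

## References

1. P. Biler, J. Zienkiewicz, Blowing up radial solutions in the minimal Keller–Segel model of chemotaxis, *J. Evol. Equ.* 19 (2019).
2. F. Buseghin, C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller–Segel system, arXiv:2606.20870.
3. F. Buseghin, J. Dávila, M. del Pino, M. Musso, Existence of finite time blow-up in Keller–Segel system, arXiv:2312.01475.
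4. C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller–Segel system, *Comm. Pure Appl. Math.* 75 (2022).
5. M. Fuest, Finite-time blow-up in a two-dimensional Keller–Segel system with an environmental dependent logistic source, arXiv:1905.04513.
6. M. Fuest, Approaching optimality in blow-up results for Keller–Segel systems with logistic-type dampening, arXiv:2007.01184.
7. M. A. Herrero, J. J. L. Velázquez, A blow-up mechanism for a chemotaxis model, *Ann. Scuola Norm. Sup. Pisa* 24 (1997).
8. W. Jäger, S. Luckhaus, On explosions of solutions to a system of partial differential equations modelling chemotaxis, *Trans. Amer. Math. Soc.* 329 (1992).
9. O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
10. M. Le, Blow-up prevention by sub-logistic sources in 2d Keller–Segel system, arXiv:2304.04173.
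11. J. Liu, Y. Wang, T. Zhou, Finite time blowup for Keller–Segel equation with logistic damping in three dimensions, arXiv:2504.12231.
12. K. Osaki, T. Tsujikawa, A. Yagi, M. Mimura, Exponential attractor for a chemotaxis-growth system of equations, *Nonlinear Anal.* 51 (2002).
13. P. Raphaël, I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang–Mills problems, *Publ. Math. IHÉS* 115 (2012).
14. P. Raphaël, R. Schweyer, On the stability of critical chemotactic aggregation, *Math. Ann.* 359 (2014).
15. R. Schweyer, Stable blow-up dynamic for the parabolic-parabolic Patlak–Keller–Segel model, arXiv:1403.4975.
16. J. I. Tello, M. Winkler, A chemotaxis system with logistic source, *Comm. Partial Differential Equations* 32 (2007).
17. M. Winkler, Blow-up in a higher-dimensional chemotaxis system despite logistic growth restriction, *J. Math. Anal. Appl.* 384 (2011); Finite-time blow-up in low-dimensional Keller–Segel systems with logistic-type superlinear degradation, *Z. Angew. Math. Phys.* 69 (2018).
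18. T. Xiang, Sub-logistic source can prevent blow-up in the 2D minimal Keller–Segel chemotaxis system, *J. Math. Phys.* 59 (2018); arXiv:1712.04739.
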